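\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\hlight}[1]{\textit{\textbf{#1}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Wiener groups and compact homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a locally compact group satisfying the analogue of Wiener's Tauberian theorem preserves a probability measure on each of its compact homogeneous spaces. It follows that the Neretin groups, the non-discrete Burger--Mozes groups, the automorphism groups of thick non-spherical semi-regular right-angled buildings, and all non-amenable groups with a cocompact amenable subgroup are not Wiener. For connected linear algebraic groups over $p$-adic fields we obtain a necessary and sufficient condition: such a group is Wiener if and only if its irreducible admissible representations with bounded matrix coefficients are all unitarizable. We express this condition through the coadjoint orbits of the unipotent radical, and find amenable totally disconnected groups that are not Wiener.
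\end{abstract}

\maketitle

\section{Introduction}

Wiener's Tauberian theorem of 1932 \cite{Wie32} says that the Fourier transforms of the functions in a proper closed ideal of $L^1(\mathbb{R})$ have a common zero. On a general locally compact group $G$, the frequencies are replaced by the irreducible unitary representations $\tau$, and the value of $f\in L^1(G)$ at $\tau$ is the operator $\tau(f)=\int_G f(g)\tau(g)\dd g$. The theorem then becomes a property that a group may or may not have.

\begin{dfn}
A locally compact group $G$ is \hlight{Wiener} if, for each proper closed two-sided ideal $I$ of $L^1(G)$, some irreducible unitary representation $\tau$ of $G$ satisfies $\tau(I)=0$.
\end{dfn}

Nilpotent groups \cite{Lud79} and compactly generated groups of polynomial growth \cite{Los01} are Wiener. Non-compact connected semisimple Lie groups are not \cite[Appendix]{Lep76}, and neither is a certain four-dimensional solvable Lie group \cite{LP79}. Much less is known about totally disconnected locally compact groups, which we call \hlight{tdlc groups}. Carter and White \cite{CW26} recently showed that a non-amenable group with a Gelfand pair is not Wiener if one of its boundary representations, with parameter in a suitable strip, is irreducible and has a spherical coefficient that is not positive definite. They checked this for boundary transitive groups of tree automorphisms and for split reductive groups over non-archimedean local fields, using the known principal series of these groups.

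This leaves two questions. Which feature of these groups is responsible for the failure of Wiener's theorem? And is a non-unitarizable admissible representation the only possible obstruction? Our first result answers the first question for an arbitrary locally compact group. It needs no Gelfand pair and no information about irreducibility.

\begin{thmA}
Let $G$ be a locally compact group and $H$ a closed subgroup such that $G/H$ is compact. If $G$ is Wiener, then $G/H$ carries a $G$-invariant probability measure.
\end{thmA}

The subgroup $H$ need not be amenable, so $G/H$ can be much larger than any geometric boundary. We use this freedom in parts $(iii)$ and $(iv)$ of the next theorem.

\begin{thmB}
None of the following groups is Wiener.
\begin{enumerate}[(i)]
\item A non-amenable locally compact group with a closed cocompact amenable subgroup.
\item The Neretin groups $\mathcal{N}_{d,k}$.
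\item A non-discrete closed group of automorphisms of a locally finite tree without leaves that acts cocompactly, has Tits' independence property, and is generated by its compact subgroups.
\item The group of type-preserving automorphisms of a thick, locally finite, semi-regular right-angled building with infinite Weyl group.
\end{enumerate}
\end{thmB}

By Monod's Iwasawa decomposition \cite{Mon20}, part $(i)$ contains the main results of \cite{CW26}. Part $(iii)$ covers the Burger--Mozes group $U(F)$ \cite{BM00} whenever it is non-discrete. It also covers every non-discrete, topologically simple, closed cocompact group with the independence property on such a tree. These groups need not be transitive on the boundary, and when they are not, they have no cocompact amenable subgroup.

We answer the second question for algebraic groups. Let $k$ be a finite extension of $\mathbb{Q}_p$, let $\mathbf{G}$ be a connected linear algebraic $k$-group, and put $G=\mathbf{G}(k)$. Let $N$ be the group of $k$-points of the unipotent radical and $\n$ its Lie algebra. For $\ell\in\n^*$, put $\n(\ell)=\{x\in\n:\ell([x,\n])=0\}$. We call $\ell$ \hlight{singular} if some $k$-cocharacter $\mathbb{G}_m\to\mathbf{G}$ fixes $\ell$ and acts non-trivially on $\n/\n(\ell)$. By the theories of Kirillov and Mackey, the restriction to $N$ of an irreducible unitary representation of $G$ is carried by a single $G$-orbit in $\n^*$. We say that the representation \hlight{lies over} the points of this orbit.

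\begin{thmC}
The following are equivalent:
\begin{enumerate}[(i)]
\item $G$ is Wiener;
\item every irreducible admissible smooth representation of $G$ with bounded matrix coefficients is unitarizable;
\item $G$ is amenable, and no admissible irreducible unitary representation of $G$ lies over a singular functional.
\end{enumerate}
\end{thmC}

\begin{corD}
Suppose that $G=\mathbf{G}(k)$ is amenable.
\begin{enumerate}[(i)]
\item If some singular functional has a closed $G$-orbit, then $G$ is not Wiener.
\item If there is no singular functional, or if some $k$-cocharacter has only positive weights on $\n$, then $G$ is Wiener.
\item Suppose that $\mathbf{G}$ has $k$-rank one, and let $\n=\bigoplus_{j\in\mathbb{Z}}\n_j$ be the weight decomposition under a maximal split torus. Then $G$ is Wiener if and only if $[\n_j,\n_{-j}]=0$ for all $j\neq0$.
\end{enumerate}
\end{corD}

For instance, minimal parabolic subgroups of $p$-adic reductive groups are Wiener. On the other hand, the semidirect product of the Heisenberg group over $k$ with $k^\times$, acting by $a\cdot(x,y,z)=(ax,a^{-1}y,z)$, is not. It is the $p$-adic version of the group in \cite{LP79}, and to our knowledge it is the first amenable tdlc group known not to be Wiener. Along the way we prove that locally elliptic tdlc groups are Wiener, which settles the Wiener part of \cite[Question 8.7]{Car25}.

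Several ingredients come from earlier work. Proposition \ref{prop:god} is a variant of the argument of Godement \cite{God52} that is used in \cite{CW26}, and the representations of Section \ref{sec:hom} generalise those of \cite{CW26}. Samei and Wiersma \cite{SW20} also obtain non-real spectrum from a scale of $L^p$-representations. Singular functionals are modelled on the work of Boidol \cite{Boi80} and Poguntke \cite{Pog83} on exponential Lie groups. The construction in Section \ref{sec:trees} is a covering argument in the style of \cite{BK90} and \cite{RS20}.

These results do not characterise all Wiener groups. Theorem A says nothing about discrete groups, and we do not treat arbitrary closed groups of tree automorphisms. We also do not know whether the converse of Corollary D$(i)$ holds in general.

\section{Preliminaries on representations and ideals}

\subsection{Conventions}
Ideals are two-sided, and integration is with respect to a left Haar measure. We often omit the symbol for convolution. For a compact subgroup $K\leqslant G$, we write $e_K$ for its normalised Haar measure, viewed as a measure on $G$. For a tdlc group $G$, we write $\Sm(G)$ for the algebra of locally constant compactly supported functions, and we use the basic theory of smooth and admissible representations from \cite[\S2]{BZ76}. Quotients of Wiener groups are Wiener, since $L^1(G)\to L^1(G/R)$ is a surjective $*$-homomorphism for each closed normal subgroup $R$.

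\subsection{Admissible representations}
Let $K$ be a compact subgroup of a locally compact group $G$. A strongly continuous representation of $G$ on a Banach space $E$ is \hlight{$K$-admissible} if its $K$-isotypic subspaces are finite-dimensional. If the representation is isometric, then $\mathcal{H}=e_KL^1(G)e_K$ acts on the space $E^K$ of $K$-fixed vectors.

\begin{prop}\label{prop:god}
Let $(\pi,E)$ be an isometric $K$-admissible representation of $G$, and let $M$ be a simple subquotient of the $\mathcal{H}$-module $E^K$. If $G$ is Wiener, then $M\cong\tau^K$ for some $K$-admissible irreducible unitary representation $\tau$. In particular, self-adjoint elements of $\mathcal{H}$ have real eigenvalues on $E^K$.
\end{prop}

\begin{proof}
Write $e=e_K$. By Burnside's theorem, the action $\sigma:\mathcal{H}\to\End(M)$ is surjective. Put
\[ I=\{a\in L^1(G):\sigma(ebace)=0\text{ for all }b,c\in L^1(G)\}. \]
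This is a closed ideal that contains $\ker\pi$. We have $I\cap\mathcal{H}=\ker\sigma$, so $I$ is proper.

The ideal $I$ is prime. Indeed, if $a,a'\notin I$, choose $x=ebace$ and $x'=eb'a'c'e$ outside $\ker\sigma$. Some $d\in\mathcal{H}$ satisfies $\sigma(xdx')\neq0$, and then $a(cdb')a'\notin I$.

For a finite set $F\subseteq\widehat K$ containing the trivial representation, let $p_F$ be the corresponding central idempotent measure on $K$. Let $B_F$ be the image of $p_FL^1(G)p_F$ in $L^1(G)/I$. This algebra is prime, and it is finite-dimensional because $\pi(p_F)$ has finite rank. Hence $B_F$ is simple. It contains $\mathcal{H}/\ker\sigma$.

Now let $\tau$ be an irreducible unitary representation with $\tau(I)=0$. For all large $F$, it is non-zero on $B_F$, and therefore faithful on $B_F$. The range of $\tau(p_F)$ is topologically irreducible under $B_F$, so it is finite-dimensional. Likewise $\tau^K$ is a non-zero irreducible module over $\mathcal{H}/\ker\sigma\cong\End(M)$, so it is isomorphic to $M$.
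\end{proof}

\begin{cor}\label{cor:bounded}
Let $G$ be a Wiener tdlc group. Then every irreducible admissible smooth representation $V$ of $G$ with bounded matrix coefficients is unitarizable.
\end{cor}

\begin{proof}
Fix a non-zero smooth linear form $\widetilde v$ on $V$, and complete $V$ in the invariant norm $\norm{v}=\sup_g|\widetilde v(gv)|$. Choose a compact open subgroup $K$ with $V^K\neq0$. The $K$-isotypic subspaces of $V$ are finite-dimensional, so they are unchanged by completion. Proposition \ref{prop:god} gives an admissible irreducible unitary representation $\tau$ with $\tau^K\cong V^K$. The smooth vectors of $\tau$ form an irreducible smooth representation. Such a representation is determined by its non-zero Hecke module of $K$-fixed vectors, so it is isomorphic to $V$.
\end{proof}

\subsection{Compact homogeneous spaces}\label{sec:hom}
Let $H$ be a closed subgroup of $G$ such that $Y=G/H$ is compact, and let $o\in Y$ be the base point. We recall some facts from \cite[\S2.6]{Fol16}. The space $Y$ carries a quasi-invariant probability measure $\mu$ of full support whose cocycle
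\[ c(g,y)=\frac{\mathrm{d}g\mu}{\mathrm{d}\mu}(y) \]
is continuous and positive. These properties persist if we average $\mu$ over a compact subgroup. There is a $G$-invariant probability measure on $Y$ if and only if $\Delta_G|_H=\Delta_H$, and this holds if and only if $c(h,o)=1$ for all $h\in H$. By Weil's integration formula, if $f\in C_c(G)$ and $\nu$ is a probability measure on $Y$, then $f*\nu$ has a continuous density with respect to $\mu$. This density is strictly positive if $f\geqslant0$ is strictly positive on a large enough compact set.

For $z\in\mathbb{C}$, define
\[ \pi_z(g)\xi(y)=c(g,y)^z\,\xi(g^{-1}y). \]
If $0<\Re z<1$, a change of variables shows that $\pi_z$ is isometric on $L^{1/\Re z}(Y,\mu)$. It is strongly continuous, because $c$ is continuous and $C(Y)$ is dense. In particular, $\pi_{1/2}$ is a unitary representation.

\subsection{Locally elliptic groups}
A tdlc group $G_0$ is \hlight{locally elliptic} if each compact subset lies in a compact open subgroup. In this case $\Sm(G_0)$ is a directed union of finite-dimensional $C^*$-algebras. So every ideal $P$ of $\Sm(G_0)$ is self-adjoint, and $\Sm(G_0)/P$ has a unique $C^*$-norm. This has two consequences. First, if $P$ is proper, then some irreducible unitary representation of $G_0$ annihilates $P$. Second, a unitary representation $\rho'$ is weakly contained in $\rho$ as soon as it annihilates $\ker\rho\cap\Sm(G_0)$.

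\begin{prop}
Every locally elliptic tdlc group $G$ is Wiener.
\end{prop}

\begin{proof}
Let $I$ be a proper closed ideal. Then $I\cap\Sm(G)$ is proper, so some irreducible unitary representation $\tau$ annihilates it. Let $a\in\Sm(G)$ with $\tau(a)\neq0$. There is a projection $q\in\Sm(G)$ with $\tau(q)\neq0$ and $a^*aq=\norm{\tau(a)}^2q$. Since $q\notin I$, we get
\[ \norm{\tau(a)}^2\leqslant\norm{a^*a+I}\leqslant\norm{a}_1\norm{a+I}. \]
By continuity, this inequality holds for all $a\in L^1(G)$. Hence $\tau(I)=0$.
\end{proof}

The next lemma will let us move a closed ideal to the boundary of an orbit.

\begin{lem}\label{lem:enlarge}
Let $G_0$ be an open, normal, locally elliptic subgroup of a tdlc group $G$, and let $I$ be a closed ideal of $L^1(G)$. Let $P$ be a proper ideal of $\Sm(G_0)$ that is invariant under conjugation by $G$ and contains $I\cap\Sm(G_0)$. Then the closed ideal of $L^1(G)$ generated by $I$ and $P$ is proper.
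\end{lem}

\begin{proof}
Let $P'$ be the span of the elements $\delta_ga$ with $g\in G$ and $a\in P$. It is an ideal of $\Sm(G)$, so the closed ideal in question is the closure of $I+P'$. Choose a compact open subgroup $U\leqslant G_0$ with $e=e_U\notin P$.

Suppose that $\norm{e-i-m}_1<1$ for some $i\in I$ and $m\in P'$. After multiplying by $e$ on both sides, we may assume that $i,m\in eL^1(G)e$. Then $i+m$ is invertible in this Banach algebra, so $e-bm\in I$ for some $b\in L^1(G)$.

Write $m=\sum_j\delta_{g_j}a_j$ with $a_j\in P$. The $a_j$ lie in a finite-dimensional $C^*$-subalgebra of $\Sm(G_0)$. Let $q\in P$ be the unit of the ideal they generate in that subalgebra. Then $mq=m$, so
\[ e-eq=(e-bm)-(e-bm)q\in I\cap\Sm(G_0)\subseteq P. \]
This gives $e\in P$, a contradiction.
\end{proof}

\section{Proof of Theorem A}

We keep the notation of Section \ref{sec:hom}. The main step is to produce a non-real eigenvalue by perturbing a Perron root.

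\begin{prop}\label{prop:perron}
Suppose that a compact subgroup $K\leqslant G$ has finitely many orbits on $Y=G/H$, and that $Y$ has no $G$-invariant probability measure. Take $\mu$ to be $K$-invariant. Then there exist $z$ with $0<\Re z<1/2$ and a self-adjoint $f\in C_c(K\backslash G/K)$ such that $\pi_z$ is $K$-admissible on $E=L^{1/\Re z}(Y,\mu)$ and $\pi_z(f)$ has a non-real eigenvalue on $E^K$. In particular, $G$ is not Wiener.
\end{prop}

\begin{proof}
Let $Y_1,\dots,Y_r$ be the $K$-orbits. They are closed and finite in number, so they are open. Since $\mu$ is $K$-invariant, $K$ acts by translations under every $\pi_z$. The Peter--Weyl theorem then shows that $\pi_z$ is $K$-admissible. For every $z$, the space of $K$-fixed vectors is the span of the functions $1_{Y_j}$.

Choose $y_i\in Y_i$, and choose $g_{ij}\in G$ with $g_{ij}^{-1}y_i\in Y_j$. By hypothesis there is $h\in H$ with $c(h,o)\neq1$. Take a self-adjoint $f\in C_c(K\backslash G/K)$ with $f\geqslant0$ and $\int f=1$ that is strictly positive at $h$ and at every $g_{ij}$. On the $K$-fixed vectors, $\pi_z(f)$ has the matrix
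\[ A(z)_{ij}=\int_Gf(g)\,c(g,y_i)^z\,1_{Y_j}(g^{-1}y_i)\dd g. \]
The entries are entire functions of $z$, and they are strictly positive for real $z$. For real $t$, let $\lambda(t)$ be the Perron root of $A(t)$. It is a simple eigenvalue, so $\lambda$ is real analytic, and near each real point it extends to a holomorphic branch of eigenvalues of $A(z)$.

The matrix $A(0)$ is stochastic, so $\lambda(0)=1$. We claim that $\lambda(1/2)\neq1$. Otherwise there is a strictly positive, locally constant function $\xi$ with $\pi_{1/2}(f)\xi=\xi$. Since $\pi_{1/2}$ is unitary, strict convexity gives $\pi_{1/2}(g)\xi=\xi$ whenever $f(g)>0$. Both sides are continuous functions on $Y$. Taking $g=h$ and evaluating at $o$ gives $c(h,o)=1$, which is false.

So $\lambda$ is not constant. Its holomorphic extension near $1/4$ is therefore an open map, and it takes a non-real value at some $z$ with $0<\Re z<1/2$. The last assertion follows from Proposition \ref{prop:god}.
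\end{proof}

If $G$ is tdlc, then any compact open subgroup has finitely many orbits on $Y$, and Theorem A follows. For the general case we remove the amenable radical.

\begin{lem}\label{lem:radical}
Let $R$ be a closed, normal, amenable subgroup of $G$, and put $L=\overline{RH}$. If $G/L$ has a $G$-invariant probability measure, then so does $G/H$.
\end{lem}

\begin{proof}
The compact space $L/H$ has an $R$-invariant probability measure $\nu$. Since $R$ is normal, every $L$-translate of $\nu$ is $R$-invariant. After convolving with a suitable function in $C_c(L)$, we may assume that $\nu$ has a continuous positive density with respect to a quasi-invariant measure as in Section \ref{sec:hom}.

For $l\in L$, the function $\mathrm{d}l\nu/\mathrm{d}\nu$ is then continuous and $R$-invariant. As $R$ has a dense orbit in $L/H$, this function is constant, and so it equals $1$. Thus $\nu$ is $L$-invariant, which means that $\Delta_L|_H=\Delta_H$. By hypothesis $\Delta_G|_L=\Delta_L$, so $\Delta_G|_H=\Delta_H$.
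\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose that $G/H$ has no invariant probability measure, and let $R$ be the amenable radical of $G$. It suffices to show that $G/R$ is not Wiener. By \cite[Theorem 3.3.3]{BM02}, the identity component $S$ of $G/R$ is a semisimple Lie group with trivial centre and no compact factors.

If $S$ is trivial, then $G/R$ is tdlc. By Lemma \ref{lem:radical}, its compact homogeneous space $G/\overline{RH}$ has no invariant probability measure, so Proposition \ref{prop:perron} applies.

If $S$ is non-trivial, then $G/R$ acts continuously by conjugation on the flag manifold of minimal parabolic subgroups of $S$. A maximal compact subgroup of $S$ is transitive on this manifold, and $S$ preserves no probability measure on it. So Proposition \ref{prop:perron} applies again.
\end{proof}

\section{Proof of Theorem B}

In each case we exhibit a compact homogeneous space with no invariant probability measure. For a second countable group, it is enough to give a continuous transitive action on a compact Hausdorff space with no such measure.

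\subsection{Proof of Theorem B(i) and (ii)}
If $H$ is amenable and $G/H$ has an invariant probability measure, then $G$ is amenable. This proves $(i)$.

The Neretin group acts continuously on the boundary of a rooted tree. The automorphism group of that tree is a compact open subgroup that is transitive on the boundary, so an invariant probability measure would have to be the uniform one. But the Neretin group maps some balls onto balls of different measure. This proves $(ii)$.

\subsection{Proof of Theorem B(iii)}\label{sec:trees}
Let $G\leqslant\Aut(T)$ be as in the statement. For a closed group, the independence property is equivalent to the following condition \cite{BEW15}: an automorphism lies in $G$ if it agrees on the star of each vertex with some element of $G$. This condition survives barycentric subdivision, so we may assume that $G$ has no inversions. Since $G$ is generated by vertex stabilisers, the finite graph $Q=G\backslash T$ is a tree \cite[I.5.4]{Ser80}.

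The action is minimal, because it is cocompact and $T$ has no leaves. The tree is not a line, because $G$ is non-discrete. No end is fixed, since otherwise the compact subgroups, and hence $G$, would preserve each horosphere. It follows that every segment of $T$ lies on the axis of a hyperbolic element of $G$ \cite[Lemma 4.3]{Pau89}.

For each vertex $y$ of $Q$, fix a lift $\widetilde y$. Let $X_y$ be the set of oriented edges issuing from $\widetilde y$, and let $F_y$ be the permutation group induced on $X_y$ by the stabiliser of $\widetilde y$. The $F_y$-orbits are the sets $X_a$ of edges lying over the oriented edges $a$ of $Q$ that issue from $y$. A \hlight{frame} at a vertex $v$ over $y$ is a bijection from the star of $v$ to $X_y$ induced by an element of $G$.

As $G$ is non-discrete, some non-trivial element fixes an edge. We may therefore choose a vertex $v_0=\widetilde y_0$ and $f\in F_{y_0}$ such that $f$ fixes some $x_1\in X_{y_0}$ and moves some $x_2\in X_{y_0}$. Let $n>1$ be the size of the $\langle f\rangle$-orbit of $x_2$. Choose a hyperbolic element $g\in G$ whose axis enters $v_0$ along the reverse of $x_1$ and leaves along $x_2$. Let $v_0,v_1,\dots,v_r=gv_0$ be the corresponding segment of the axis.

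\emph{Step 1: a finite graph.} We build a finite connected graph $Z$ over $Q$. Each vertex $z$ over $y$ comes with a subgroup $F_z\leqslant F_y$, and the half-edges at $z$ are the $F_z$-orbits in $X_y$. We use \emph{plain} vertices, for which $F_z=\{1\}$, and \emph{special} vertices, which lie over $y_0$ and have $F_z=\langle f\rangle$. The edges of $Z$ are formed by pairing half-edges over $a$ with half-edges over the reverse edge $\bar a$.

For such a pairing to exist, there must be equally many half-edges over $a$ and over $\bar a$, for every $a$. Start with one special and one plain vertex over $y_0$. Since $Q$ is a tree, we can solve these equations one at a time, moving away from $y_0$, with a positive rational number of plain vertices over each $y$. After multiplying by a large integer, all the numbers are integers, and there are at least $r$ plain vertices over each $y$.

We first form a cycle $z_0,z_1,\dots,z_{r-1},z_0$ that copies the segment $v_0,\dots,v_r$. The vertex $z_0$ is special. The cycle leaves it by the half-edge $\langle f\rangle x_2$ and returns to it by $\{x_1\}$. The other $z_i$ are distinct plain vertices, and at $z_i$ the cycle uses the images of the two edges of the axis under a frame at $v_i$. We pair the remaining half-edges arbitrarily, and let $Z$ be the connected component of the cycle.

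\emph{Step 2: a homogeneous space.} A \hlight{marking} $m$ assigns to each vertex $v$ of $T$ a vertex $m(v)$ of $Z$ over the same vertex of $Q$, together with an $F_{m(v)}$-orbit of frames at $v$. These data assign a half-edge $m(e)$ at $m(v)$ to each oriented edge $e$ issuing from $v$. We require that $m(e)$ and $m(\bar e)$ be paired in $Z$, for every $e$.

The markings form a closed subset $Y$ of a product of finite sets, and $G$ acts continuously on $Y$. Each $F_y$ is transitive on each $X_a$, so a marking can be built outwards from any vertex. Thus $Y\neq\emptyset$. Since $Z$ is connected, every marking takes every vertex of $Z$ as a value.

To see that $G$ is transitive on $Y$, let $m,m'\in Y$ and choose vertices with $m(v)=m'(v')$. We define an automorphism $\gamma$ outwards from $v$. On the star of $v$, put $\gamma=\theta'^{-1}\theta$, where $\theta$ is a frame of $m$ at $v$ and $\theta'$ is a frame of $m'$ at $v'$. Suppose that we reach a new vertex $u$, and let $e$ be the edge from $u$ towards $v$. Then $m(u)=m'(\gamma u)$ and $m(e)=m'(\gamma e)$. So there are frames $\theta$ of $m$ at $u$ and $\theta'$ of $m'$ at $\gamma u$ with $\theta(e)=\theta'(\gamma e)$, and we put $\gamma=\theta'^{-1}\theta$ on the star of $u$. The independence property gives $\gamma\in G$, and $\gamma m=m'$ by construction.

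\emph{Step 3: there is no invariant measure.} Suppose that $\nu$ is a $G$-invariant probability measure on $Y$. For $z\in Z$, put $w(z)=\nu\{m:m(v)=z\}$, where $v$ is any vertex of $T$ over the same vertex of $Q$ as $z$. This number is positive and does not depend on $v$.

Let $b$ be a half-edge at $z$ over $a$, and let $|b|$ be its size as an orbit. If $m(v)=z$, then exactly $|b|$ of the $|X_a|$ edges over $a$ issuing from $v$ are marked $b$. By invariance, each edge $e$ over $a$ therefore satisfies
\[ \nu\{m:m(e)=b\}=w(z)\,|b|/|X_a|. \]
If $b$ is paired with the half-edge $\bar b$ at $z'$, then the same event is given by $m(\bar e)=\bar b$. Hence
\[ w(z)\,|b|/|X_a|=w(z')\,|\bar b|/|X_{\bar a}|. \]
Multiply these identities around the cycle of Step 1. The factors $w(z)$ cancel. So do the factors $|X_a|$, because a closed path in the tree $Q$ crosses each edge equally often in both directions. What remains is $n=1$, a contradiction. \qed

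\subsection{Proof of Theorem B(iv)}
Let $G$ be the group in question, and let $q_r\geqslant3$ be the number of chambers in an $r$-panel. We use \cite{Cap14} as a reference. The chambers can be identified with the elements of the graph product $\Gamma$ of the groups $\mathbb{Z}/q_r$, and $G$ is transitive on them. Since the Weyl group is infinite, it has two generators $s,t$ that do not commute.

Let $Y$ be the compact $G$-space of all maps $m$ from the set of chambers to $\{s,t\}$ such that:
\begin{itemize}
\item $m$ is constant on each $r$-panel with $r\neq s,t$;
\item for $r\in\{s,t\}$, each $r$-panel has exactly one chamber $c$ with $m(c)=r$.
\end{itemize}
To see that $Y\neq\emptyset$, use the retraction $\Gamma\to\mathbb{Z}/q_s*\mathbb{Z}/q_t$ to map chambers to edges of the Bass--Serre tree, and orient that tree towards an end. Put $m(c)=s$ if the edge of $c$ points away from its $s$-vertex, and $m(c)=t$ otherwise.

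An invariant probability measure on $Y$ would give the events $m(c)=s$ and $m(c)=t$ the probabilities $1/q_s$ and $1/q_t$. This is impossible, since their sum is less than $1$. It remains to show that $G$ is transitive on $Y$.

Fix a chamber $c_0$, and let $B_n$ be the ball of radius $n$ around it. As $G$ is transitive on chambers, we need only consider $m,m'\in Y$ with $m(c_0)=m'(c_0)$. We show that if $m$ and $m'$ agree on $B_n$, then an element of $G$ fixing $B_n$ makes them agree on $B_{n+1}$. The resulting sequence of automorphisms converges in $G$, which will finish the proof.

Let $c\in B_{n+1}\smallsetminus B_n$ with $m(c)\neq m'(c)$. The Weyl distance from $c_0$ to $c$ has no descent $r\neq s,t$, since $m$ and $m'$ are constant on $r$-panels. Distinct descents commute, so there is exactly one descent, say $s$. Let $\sigma$ be the $s$-panel of $c$, and let $c^-\in B_n$ be its chamber nearest to $c_0$. On $\sigma$, the maps $m$ and $m'$ differ by a transposition that fixes $c^-$. By \cite[Proposition 4.2]{Cap14}, this transposition extends to an element $\gamma\in G$ that fixes every chamber whose projection to $\sigma$ is $c^-$.

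We claim that $\gamma$ fixes $B_{n+1}\smallsetminus\sigma$. Let $R\supseteq\sigma$ be the residue whose type consists of $s$ and the generators commuting with it. It contains all panels parallel to $\sigma$. Since $s$ is the only descent, $c^-$ is the projection of $c_0$ to $R$. Suppose that a chamber $x$ does not project to $c^-$ in $\sigma$. Then a minimal gallery from $c_0$ to $x$ crosses a panel parallel to $\sigma$, so it contains a chamber $x'\in R$ that does not project to $c^-$. Hence
\[ d(c_0,x)\geqslant d(c_0,x')=n+d(c^-,x')\geqslant n+1, \]
and $d(c_0,x)=n+1$ forces $x=x'\in\sigma$. This proves the claim. We can therefore correct the finitely many panels $\sigma$ one at a time. \qed

\section{Proof of Theorem C}

The implication $(i)\Rightarrow(ii)$ is Corollary \ref{cor:bounded}. Fix a Levi decomposition $\mathbf{G}=\mathbf{N}\rtimes\mathbf{L}$, and let $\mathbf{S}$ be the maximal split central torus of $\mathbf{L}$. We denote groups of $k$-points by the corresponding light letters, and refer to \cite{PR94} for standard facts about them.

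Suppose first that $\mathbf{L}$ has a proper parabolic $k$-subgroup. The corresponding flag variety is a compact homogeneous space of $G$ with no invariant probability measure, so $G$ is not amenable. Let $K$ be a compact open subgroup, and take $E$ and $f$ from Proposition \ref{prop:perron}. The non-real eigenvalue of $f$ occurs on $V^K$ for some irreducible subquotient $V$ of the smooth vectors of $E$, so $V$ is not unitarizable. Smooth linear forms on the smooth vectors of $E$ factor through finite rank projections, so they are continuous. Hence $V$ has bounded matrix coefficients, and all three conditions of Theorem C fail.

From now on we assume that $\mathbf{L}$ has no proper parabolic $k$-subgroup. Then $(\mathbf{L}/\mathbf{S})(k)$ is compact and $G$ is amenable.

\subsection{Notation and standard facts}
Fix a uniformiser $\varpi$ and a non-trivial unitary character $\psi$ of $k$. Let $L_0$ be the common kernel of the absolute values of the $k$-characters of $\mathbf{L}$. It is a compact open normal subgroup of $L$, and $L/L_0$ is free abelian of finite rank. Put
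\[ G_0=NL_0,\qquad \Lambda=\{\lambda(\varpi):\lambda\text{ a cocharacter of }\mathbf{S}\}. \]
Then $G_0$ is open, normal and locally elliptic. The group $\Lambda$ is central in $L$, and it embeds in $G/G_0$ with finite index. We use the following three facts.

\emph{Orbits.} The $N$-orbits in $\n^*$ are closed, and $N\ell=(\mathbf{N}\ell)(k)$. The $G$-orbits are locally closed, and the orbit maps $G\to G\ell$ are open. If $\ell'\in\overline{G\ell}\smallsetminus G\ell$, then $\dim\mathbf{G}\ell'<\dim\mathbf{G}\ell$.

\emph{Kirillov theory} \cite{Moo65,BS08}. Inducing $\psi\circ\ell\circ\log$ from a polarisation gives an admissible irreducible unitary representation $\pi_\ell$ of $N$. The map $\ell\mapsto\pi_\ell$ induces a $G$-equivariant homeomorphism $\n^*/N\to\widehat N$.

\emph{Mackey theory} \cite{Mac58}. Let $M$ be the stabiliser of $N\ell$ in $L$, and put $M_0=M\cap L_0$. Each $\rho\in\widehat{G_0}$ is contained in $\Ind_N^{G_0}\pi_\ell$ for some $\ell$, which is unique up to $G_0$. We say that $\rho$ \hlight{lies over} $\ell$. In that case $\rho|_N$ is weakly equivalent to $\{\pi_{l\ell}:l\in L_0\}$. Moreover $\rho=\Ind_{NM_0}^{G_0}\sigma$, where $\sigma|_N=\pi_\ell\otimes1$ and $\sigma(m)=u_m\otimes\tau_m$ for $m\in M_0$. Here $u_m$ implements the action of $m$ on $\pi_\ell$.

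Since $G_0/N$ is compact, $\Ind_N^{G_0}\pi_\ell$ is admissible. So for each compact open subgroup $U$, only finitely many $\rho$ over $\ell$ have non-zero $U$-fixed vectors.

\subsection{Stabilisers}
Put $\Lambda_\ell=\Lambda\cap M$. This group depends only on the orbit $G\ell$. Its Zariski closure is a split torus $\mathbf{D}$. The stabiliser of $\ell$ in $\mathbf{N}\rtimes\mathbf{D}$ maps onto $\mathbf{D}$, so it contains an $N$-conjugate of $\mathbf{D}$. Hence $\Lambda_\ell$ fixes a point of $N\ell$, and we always take $\ell$ to be such a point. Let $\n=\bigoplus_\alpha\n_\alpha$ be the decomposition into weights $\alpha:\Lambda_\ell\to\varpi^{\mathbb{Z}}$.

\begin{lem}\label{lem:sing}
The functional $\ell$ is singular if and only if $\ell([\n_\alpha,\n_{\alpha^{-1}}])\neq0$ for some $\alpha\neq1$. If $\ell$ is not singular, then $G$ has a closed normal subgroup $J\leqslant N$ such that $\Lambda_\ell$ is central in $G/J$ and every $\pi_{g\ell}$, for $g\in G$, is trivial on $J$.
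\end{lem}

\begin{proof}
Suppose that $\ell([\n_\alpha,\n_{\alpha^{-1}}])\neq0$ with $\alpha\neq1$. Choose $\lambda(\varpi)\in\Lambda_\ell$ outside $\ker\alpha$. By Zariski density $\lambda$ fixes $\ell$, and it acts non-trivially on $\n/\n(\ell)$. So $\ell$ is singular.

Suppose instead that all these pairings vanish. By the Jacobi identity,
\[ \mathfrak{j}=\sum_{\alpha\neq1}\big(\n_\alpha+[\n_\alpha,\n_{\alpha^{-1}}]\big) \]
is an ideal of $\n$. It is $L$-invariant and $\ell$ vanishes on it, so every $g\ell$ vanishes on it. Thus $J=\exp\mathfrak{j}$ has the stated properties.

It remains to see that $\ell$ is then not singular. A cocharacter that fixes $\ell$ is conjugate, by some $n\in N$, to a cocharacter $\lambda$ of $\mathbf{S}$ that fixes $n\ell$. Then $\lambda(\varpi)\in\Lambda_\ell$, so $\lambda$ acts trivially on $\n/\mathfrak{j}$. Since $\mathfrak{j}\subseteq\n(n\ell)$, it acts trivially on $\n/\n(n\ell)$.
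\end{proof}

\begin{lem}\label{lem:extend}
Let $\rho\in\widehat{G_0}$ lie over $\ell$, and let $G_\rho$ be its stabiliser in $G$. There is a finite index subgroup $\Lambda'\leqslant\Lambda_\ell$ such that $\rho$ extends to a unitary representation $\widetilde\rho$ of $G_0\Lambda'$. The group $G_0\Lambda'$ has finite index in $G_\rho$.
\end{lem}

\begin{proof}
An $\mathbf{S}$-invariant flag of ideals of $\n$ gives a $\Lambda_\ell$-invariant Vergne polarisation of $\ell$. Using it, we extend $\pi_\ell$ to a unitary representation $\omega$ of $N\rtimes\Lambda_\ell$.

Let $s\in\Lambda_\ell$ and $m\in M_0$. These elements commute, so by Schur's lemma $\omega(s)\otimes1$ commutes with $\sigma(m)$ up to a scalar $\beta_s(m)$. Each $\beta_s$ is a continuous character of the profinite group $M_0$, so it has finite order. Hence the homomorphism $s\mapsto\beta_s$ has a kernel $\Lambda'$ of finite index. Setting $\sigma(s)=\omega(s)\otimes1$ extends $\sigma$ to $NM_0\Lambda'$, and inducing to $G_0\Lambda'$ gives $\widetilde\rho$.

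For the last assertion, note that $G_\rho\subseteq G_0M$. So it suffices to show that $M/\Lambda_\ell$ is compact. The group $M$ is algebraic, so its image in the compact group $(\mathbf{L}/\mathbf{S})(k)$ is closed. Thus $M/(M\cap S)$ is compact. Finally, $M\cap S$ contains the $k$-points of a split subtorus of $\mathbf{S}$ with finite index, and $\Lambda$ meets these in a cocompact subgroup.
\end{proof}

Call $\rho\in\widehat{G_0}$ \hlight{proper} if the direct sum of its distinct $G$-translates is admissible. In that case $\Ind_{G_0\Lambda'}^G\widetilde\rho$ is admissible, because its restriction to $G_0$ contains each translate of $\rho$ with finite multiplicity. Its irreducible summands are admissible representations of $G$ that lie over $\ell$.

\begin{lem}\label{lem:proper}
Let $\rho\in\widehat{G_0}$ lie over $\ell$. If $\rho$ is not proper, then some $\rho'\in\widehat{G_0}$ is weakly contained in the orbit $G\rho$ and lies over a point of $\overline{G\ell}\smallsetminus G\ell$.
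\end{lem}

\begin{proof}
There are a compact open subgroup $U$ and infinitely many distinct translates $\rho_n$ of $\rho$ with $\rho_n(e_U)\neq0$. Say that $\rho_n$ lies over $\ell_n\in G\ell$. Only finitely many $\rho_n$ lie over a given $G_0$-orbit, so we may assume that the orbits $G_0\ell_n$ are distinct.

The ideal $\{a\in\Sm(G_0):\rho_n(a)=0\text{ for all large }n\}$ does not contain $e_U$. So it is annihilated by some $\rho'\in\widehat{G_0}$, which lies over some $\ell'$. For every $m$, the representation $\rho'$ is weakly contained in $\bigoplus_{n\geqslant m}\rho_n$. Restricting to $N$, we find that $\ell'$ lies in the closure of $\bigcup_{n\geqslant m}G_0\ell_n$ for every $m$. The $G_0$-orbits are open in $G\ell$, and the $G_0\ell_n$ are distinct. Hence $\ell'\notin G\ell$.
\end{proof}

\subsection{Proof that (iii) implies (i)}
Let $I$ be a proper closed ideal of $L^1(G)$. Then $I_0=I\cap\Sm(G_0)$ is a proper $G$-invariant ideal of $\Sm(G_0)$. Among the $\rho\in\widehat{G_0}$ that annihilate $I_0$, choose one that lies over a functional $\ell$ with $\dim\mathbf{G}\ell$ minimal. By Lemma \ref{lem:proper}, $\rho$ is proper. So an admissible irreducible unitary representation of $G$ lies over $\ell$, and $(iii)$ implies that $\ell$ is not singular. Take $J$ and $\Lambda'$ from Lemmas \ref{lem:sing} and \ref{lem:extend}.

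Let $P\supseteq I_0$ be the common kernel in $\Sm(G_0)$ of the translates of $\rho$. By Lemma \ref{lem:enlarge}, the closed ideal $I'$ generated by $I$ and $P$ is proper. Choose a compact open subgroup $U\leqslant G_0$ with $e=e_U\notin I'$. The image of $eL^1(G)e$ in $L^1(G)/I'$ is a non-zero unital Banach algebra. So there is a continuous homomorphism $\varphi$ from $eL^1(G)e$ onto a simple unital Banach algebra $B$ that vanishes on $eI'e$.

Every translate of $\rho$ is trivial on $J$. Hence $\delta_ja-a\in P$ for all $j\in J$ and $a\in\Sm(G_0)$, and $L^1(G)/I'$ is a quotient of $L^1(G/J)$. So $\varphi(e\delta_se)$ is central in $B$ for $s\in\Lambda'$, and is therefore a scalar $\theta(s)$. The map $\theta$ is a bounded character of $\Lambda'$, so it is unitary.

By Schur's lemma, $\widetilde\rho(s)$ is also a scalar. After twisting $\widetilde\rho$ by a character of $G_0\Lambda'/G_0$, we may assume that $\widetilde\rho(s)=\theta(s)$. Then $\Pi=\Ind_{G_0\Lambda'}^G\widetilde\rho$ is an admissible unitary representation on which $\Lambda'$ acts by $\theta$.

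We claim that if $a\in e\Sm(G)e$ and $\Pi(a)=0$, then $\varphi(a)=0$. Write $a$ as a finite sum
\[ a=\sum_{i}\sum_{s\in\Lambda'}\delta_{g_i}a_{i,s}\delta_s,\qquad a_{i,s}\in\Sm(G_0), \]
where the $g_i$ represent distinct cosets of $G_0\Lambda'$. Put $a_i=\sum_s\theta(s)a_{i,s}$. Then
\[ \Pi(a)=\sum_i\Pi(g_i)\Pi(a_i),\qquad\varphi(a)=\sum_i\varphi(e\delta_{g_i}a_ie). \]
The space of $\Pi$ is a direct sum indexed by the group $G/G_0\Lambda'$. Each $\Pi(a_i)$ preserves the summands, and the $\Pi(g_i)$ permute them by distinct translations. So $\Pi(a)=0$ forces $\Pi(a_i)=0$ for every $i$. This means that $a_i\in P$, and the claim follows.

Thus $\varphi$, restricted to the dense subalgebra $e\Sm(G)e$, factors through the finite-dimensional $C^*$-algebra $\Pi(e\Sm(G)e)$. So $B$ is one of the simple summands of this algebra. In other words, $\varphi$ is the action of $eL^1(G)e$ on $\tau^U\neq0$, for some irreducible summand $\tau$ of $\Pi$. For $a\in I$ we get $\tau(ebace)=0$ for all $b,c\in L^1(G)$, and so $\tau(a)=0$ by irreducibility. Hence $G$ is Wiener. \qed

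\subsection{Proof that (ii) implies (iii)}
We need a decay estimate that is uniform over $N$.

\begin{lem}\label{lem:decay}
Let $N$ be the group of $k$-points of a unipotent $k$-group. Let $D$ be a group acting on $\n$ by simultaneously diagonalisable automorphisms. Suppose that $D$ fixes $\ell\in\n^*$, and that $\ell([\n_\beta,\n_{\beta^{-1}}])\neq0$ for some weight $\beta\neq1$. Then there is a weight $\alpha\neq1$ with the following property. For each compact open subgroup $W\leqslant N$ there is a constant $C$ such that
\[ |\langle\pi_\ell(n)\xi,\eta\rangle|\leqslant C\,|\alpha(s)|^{1/2}\norm{\xi}\norm{\eta} \]
whenever $n\in N$, $s\in D$, $\xi$ is fixed by $sWs^{-1}$, and $\eta$ is fixed by $W$.
\end{lem}

\begin{proof}
We use induction on $\dim\n$. Let $\mathfrak{z}$ be the centre of $\n$. If $\mathfrak{z}\cap\ker\ell\neq0$, we pass to the quotient by this $D$-invariant ideal. So we may assume that $\mathfrak{z}=kz$ with $\ell(z)=1$, and then $D$ fixes $z$.

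Since $\n$ is not abelian, its second centre contains a weight vector $y\notin\mathfrak{z}$. We may assume that $\ell(y)=0$. The centraliser $\n'$ of $y$ is a $D$-invariant ideal of codimension one. Choose a weight vector $x$ with $[x,y]=z$, and let $\gamma$ be its weight. Then $y$ has weight $\gamma^{-1}$.

Put $N'=\exp\n'$ and $\ell'=\ell|_{\n'}$. By Kirillov's construction, $\pi_\ell=\Ind_{N'}^N\pi_{\ell'}$. We realise this on vector-valued functions of $t\in k$, using the section $t\mapsto\exp(tx)$. Then $\exp(ry)$ acts as multiplication by $\psi(-rt)$, and each $n\in N$ acts by
\[ (\pi_\ell(n)\xi)(t)=\pi_{\ell'}(n'_t)\,\xi(t-t_0) \]
for some $t_0\in k$ and $n'_t\in N'$.

Choose a fractional ideal $\mathfrak{b}$ with $\exp(\mathfrak{b}x)\cup\exp(\mathfrak{b}y)\subseteq W$, and let $\mathfrak{b}^\perp$ be its annihilator under $\psi$. Then $\eta$ is supported in $\mathfrak{b}^\perp$ and is invariant under translation by $\mathfrak{b}$. In particular, $\norm{\eta(t)}^2\leqslant\norm{\eta}^2/\vol(\mathfrak{b})$ for all $t$. Since $\xi$ is fixed by $\exp(\gamma(s)^{-1}\mathfrak{b}y)$, it is supported in $\gamma(s)\mathfrak{b}^\perp$. So $\pi_\ell(n)\xi$ is supported in a translate of that set, and the Cauchy--Schwarz inequality gives
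\[ |\langle\pi_\ell(n)\xi,\eta\rangle|\leqslant\Big(\frac{|\gamma(s)|\vol(\mathfrak{b}^\perp)}{\vol(\mathfrak{b})}\Big)^{1/2}\norm{\xi}\norm{\eta}. \]
If $\gamma\neq1$, we take $\alpha=\gamma$.

Suppose that $\gamma=1$. Then $\n'$ contains every $\n_\beta$ with $\beta\neq1$, so the induction hypothesis applies to $\ell'$. The group
\[ W'=N'\cap\bigcap_{t\in\mathfrak{b}^\perp}\exp(-tx)W\exp(tx) \]
is compact and open in $N'$. Both $\xi$ and $\eta$ are supported in $\mathfrak{b}^\perp$, and $s$ fixes $x$. So every $\eta(t)$ is fixed by $W'$, and every $\xi(t)$ is fixed by $sW's^{-1}$. We apply the induction hypothesis to $\langle\pi_{\ell'}(n'_t)\xi(t-t_0),\eta(t)\rangle$ and integrate over $t$. The Cauchy--Schwarz inequality then gives the result.
\end{proof}

Now suppose that an admissible irreducible unitary representation $\pi$ of $G$ lies over a singular functional $\ell$. Then $\pi|_{G_0}$ is a direct sum of the translates of some $\rho\in\widehat{G_0}$ lying over $\ell$, each with finite multiplicity. Take $\Lambda'$ from Lemma \ref{lem:extend}. By Lemma \ref{lem:sing}, we may apply Lemma \ref{lem:decay} with $D=\Lambda_\ell$ to obtain a weight $\alpha$. Since $\Lambda_\ell$ embeds in the abelian group $G/G_0$, there is a homomorphism $\chi:G\to\mathbb{R}_{>0}$ that is trivial on $G_0$ and equals $|\alpha|^{-1/2}$ on $\Lambda_\ell$. Note that $\chi$ is non-trivial on $\Lambda'$.

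Let $V$ be the space of smooth vectors of $\pi$. The representation $V\otimes\chi$ is irreducible and admissible. We show that it violates $(ii)$.

\emph{Its matrix coefficients are bounded.} Let $\xi,\eta\in V$. They lie in a finite sum of $G_0$-isotypic components. So $\langle\pi(g)\xi,\eta\rangle$ vanishes outside finitely many cosets of $G_\rho$. By Lemma \ref{lem:extend}, we need only consider $g=nsc$, where $n\in N$, $s\in\Lambda'$, and $c$ lies in a fixed compact set $\Omega\subseteq L$.

Choose a compact open subgroup $W\leqslant N$ that fixes $\eta$ and all the vectors $\pi(c)\xi$ with $c\in\Omega$. Put $a=e_W\delta_ne_{sWs^{-1}}\in\Sm(N)$. Then
\[ \langle\pi(g)\xi,\eta\rangle=\langle\pi(sc)\xi,\pi(a^*)\eta\rangle. \]
As a representation of $N$, the finite sum of isotypic components containing $\eta$ is weakly contained in $\{\pi_{l\ell}:l\in\Omega'\}$ for some compact set $\Omega'\subseteq L$. Each $l\in\Omega'$ commutes with $s$, and the groups $l^{-1}Wl$ contain a common open subgroup. So Lemma \ref{lem:decay} gives
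\[ \norm{\pi(a^*)\eta}\leqslant\sup_{l\in\Omega'}\norm{\pi_\ell(l^{-1}al)}\,\norm{\eta}\leqslant C\,|\alpha(s)|^{1/2}\norm{\eta}, \]
where $C$ does not depend on $g$. Since $\chi(g)=|\alpha(s)|^{-1/2}\chi(c)$, the function $\chi(g)\langle\pi(g)\xi,\eta\rangle$ is bounded.

\emph{It is not unitarizable.} By admissibility, an invariant inner product on $V\otimes\chi$ has the form $\langle T\xi,\eta\rangle$ for an injective linear map $T:V\to V$. Invariance means that
\[ \pi(g)^{-1}T\pi(g)=\chi(g)^{-2}T\qquad(g\in G). \]
In particular, $T$ commutes with $G_0$. So it acts on the $\rho$-isotypic component through an invertible matrix on the finite-dimensional multiplicity space. That component is preserved by $\Lambda'$. Hence the eigenvalues of the matrix form a finite set of non-zero numbers that is stable under multiplication by $\chi(s)^2$ for all $s\in\Lambda'$. This is impossible, because $\chi$ is positive and non-trivial on $\Lambda'$. The proof of Theorem C is complete. \qed

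\subsection{Proof of Corollary D}
$(i)$ Let $\ell$ be singular with $G\ell$ closed. By Lemma \ref{lem:proper}, every $\rho\in\widehat{G_0}$ over $\ell$ is proper. So an admissible irreducible unitary representation of $G$ lies over $\ell$, and Theorem C applies.

$(ii)$ The first case is immediate from Theorem C. In the second case, we may conjugate the cocharacter into $\mathbf{S}$, and we obtain an element $s\in\Lambda$ that contracts $N$. Let $\pi$ be an admissible irreducible unitary representation over $\ell$, and let $\rho$ be a constituent of $\pi|_{G_0}$ over $\ell$. Choose a compact open subgroup $U\leqslant G_0$ with $\rho^U\neq0$.

Since $s$ contracts $N$ and centralises $L_0$, the group $\bigcap_{m\geqslant0}s^{-m}Us^m$ is open. It has a non-zero fixed vector in each translate $s^{-m}\rho$ with $m\geqslant0$. By admissibility, these translates are finite in number. So Lemma \ref{lem:extend} shows that a positive power of $s$ lies in $\Lambda_\ell$. This power fixes $\ell$ and contracts $\n$, so $\ell=0$, which is not singular. By Theorem C, $G$ is Wiener.

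$(iii)$ If $[\n_j,\n_{-j}]=0$ for all $j\neq0$, then by Lemma \ref{lem:sing} no functional is singular. Otherwise, choose $\ell$ that vanishes on every $\n_j$ with $j\neq0$, but not on some $[\n_j,\n_{-j}]$ with $j\neq0$. Then $\ell$ is singular and is fixed by $S$. Its $G$-orbit is closed, because $N\ell$ is closed and $S$-invariant, and $L/S$ is compact. Now apply $(i)$. \qed

\end{document}
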